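\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Optimal Cell Decompositions in $p$-adic and Real Closed Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite set of formulas $\Phi(x;y)$ over $\Q_p$ has a distal cell decomposition of exponent $|x|$. This is optimal. It improves Anderson's exponent $3|x|-2$, as well as the bound $2|x|-1$ on the dual VC density. The same method partitions $\R^d$ into $O(n^d)$ cells of constant complexity on which $n$ given polynomials of bounded degree have constant signs, and gives $\frac1r$-cuttings of size $O(r^d)$. For $d\ge4$ the previous exponent was $2d-4+\varepsilon$. We deduce Zarankiewicz bounds over non-archimedean local fields, including the Szemer\'edi--Trotter theorem over $\F_q(t)$.
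\end{abstract}
\maketitle

\section{Introduction}
A family of $n$ polynomials of bounded degree has $O(n^d)$ sign patterns on $\R^d$, but the region realizing one pattern may need many inequalities to describe. Divide-and-conquer arguments require these regions to be split into pieces of bounded complexity, and their strength depends on the number of pieces. The vertical decomposition of Chazelle, Edelsbrunner, Guibas and Sharir \cite{cegs} uses $O(n^{2d-3+\varepsilon})$ pieces for $d\ge3$, and Koltun \cite{koltun} lowered the exponent to $2d-4+\varepsilon$ for $d\ge4$. Whether some decomposition has exponent $d$ is a long-standing problem; see \cite{ams,aes}. Polynomial partitioning \cite{guth} replaces such a decomposition in many applications, but the complexity of its pieces grows with their number.

Chernikov, Galvin and Starchenko \cite{cgs} moved the problem into model theory by introducing distal cell decompositions. Anderson \cite{anderson} constructed these by induction on the number $|x|$ of variables, obtaining the exponent $2|x|-2$ in $o$-minimal expansions of groups (for $|x|\ge2$) and $3|x|-2$ in $\Q_p$. He reached the optimal exponent $|x|$ in several linear structures. Over $\Q_p$ there was a gap even for the number of types: the bound on dual VC density in \cite{adhms} is $2|x|-1$. The optimal value is known for algebraically closed valued fields \cite{bp}, but this does not cover the power predicates of $\Q_p$.

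In this article we give a construction that does not use induction on the dimension and reaches the exponent $|x|$ over both $\Q_p$ and $\R$.

\subsection{Main Results}
The terminology is recalled in Section \ref{prelim}.

\begin{thm}\label{padic}
Every finite set $\Phi(x;y)$ of formulas over the valued field $\Q_p$ has a distal cell decomposition of exponent $|x|$ whose cells are pairwise disjoint. In particular, there are $O(|B|^{|x|})$ $\Phi$-types over a finite set $B$.
\end{thm}

\begin{thm}\label{real}
For all $d,D\ge1$ there is a constant $c$ such that \textup{(1)} and \textup{(2)} hold for every real closed field $M$ and every family $F$ of $n\ge1$ polynomials of degree at most $D$ on $M^d$.
\begin{enumerate}
\item $M^d$ has a partition into at most $cn^d$ semialgebraic cells of complexity at most $c$, on each of which every member of $F$ has constant sign.
\item For $1\le r\le n$, $M^d$ has a partition into at most $cr^d$ semialgebraic cells of complexity at most $c$, on each of which all but at most $n/r$ members of $F$ have constant sign.
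\end{enumerate}
Moreover, for every finite set $\Phi(x;y)$ of formulas in the language of ordered rings there is a finite set $\Psi(x;y_1,\dots,y_k)$ of such formulas with the following property.
\begin{enumerate}
\item[(3)] For every nonempty finite $B\subseteq M^{|y|}$, the space $M^{|x|}$ is covered by $O(|B|^{|x|})$ members of $\Psi(B)$ that are not crossed by $\Phi(x;B)$.
\end{enumerate}
\end{thm}

The table compares the exponents, with $d=|x|$. The new ones are optimal, since the formulas $x_1=y,\dots,x_d=y$ have at least $n^d$ types over $n$ parameters.
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & Previous bound & This article\\ \hline
$\Q_p$, distal cell decompositions & $3d-2$ \cite{anderson} & $d$\\ \hline
$\Q_p$, dual VC density & $2d-1$ \cite{adhms} & $d$\\ \hline
$\R$, decompositions and cuttings, $d\ge4$ & $2d-4+\varepsilon$ \cite{koltun} & $d$\\ \hline
\end{tabular}
\end{center}

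Theorem \ref{real}(3) falls short of a distal cell decomposition in one respect: we do not have formulas $\theta_\psi$ that select the cells. Their role in \cite{cgs} is to yield cuttings, and Theorem \ref{real}(2) supplies optimal cuttings directly. Our proofs use polynomials in an essential way, so they do not cover general $o$-minimal or $P$-minimal structures.

Theorem \ref{padic} has a version over every non-archimedean local field (Theorem \ref{localfield}). In Section \ref{zar} we derive Zarankiewicz bounds from it, including the following.

\begin{cor*}[Corollary \ref{st}]
Let $K$ be a field of positive characteristic that has a valuation with residue field $\F_q$, such as $\F_q(t)$. Then $m$ points and $n$ lines in $K^2$ have $O_q(m^{2/3}n^{2/3}+m+n)$ incidences.
\end{cor*}

The proofs compare two points $\xi,\zeta$ through the ratios $f(\zeta)/f(\xi)$, and call them adjacent if these ratios have boundedly many orders of magnitude. The points adjacent to $\xi$ are covered by boundedly many simple sets. To bound a set of pairwise non-adjacent points, we attach to each point a polynomial of degree $O(n)$ and show that a positive proportion of these polynomials are linearly independent.

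This last step adapts the argument of R\'onyai, Babai and Ganapathy \cite{rbg} for counting zero patterns. We also use linearization as in \cite{am}, and Auerbach's device of choosing a basis of maximal determinant. The $p$-adic cells refine the classification of points by initial matroids, familiar from tropical linear spaces \cite{speyer}. The passage to cuttings follows the random sampling method of \cite{cs,cf,amsch}.

\section{Preliminaries}\label{prelim}
Let $\mathcal M$ be a structure and $\Phi(x;y)$ a finite set of formulas. Parameter sets $B\subseteq M^{|y|}$ are always finite and nonempty. A set $\Delta\subseteq M^{|x|}$ is \emph{crossed} by $\Phi(x;B)$ if some $\varphi(x;b)$ with $\varphi\in\Phi$ and $b\in B$ takes both truth values on $\Delta$. For a finite set $\Psi(x;\bar y)$ of formulas, where $\bar y=(y_1,\dots,y_k)$, let $\Psi(B)$ be the collection of sets $\psi(M^{|x|};\bar b)$ with $\psi\in\Psi$ and $\bar b\in B^k$.

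\begin{defn}[\cite{cgs,anderson}]\label{dcd}
Suppose we are given a finite set $\Psi(x;\bar y)$ and a formula $\theta_\psi(y;\bar y)$ for each $\psi\in\Psi$, all without parameters. Let $\cT(B)$ consist of the sets $\psi(M^{|x|};\bar b)$ with $\bar b\in B^k$ such that no $b\in B$ satisfies $\theta_\psi(b;\bar b)$. We call $\cT$ a \emph{distal cell decomposition} for $\Phi$ if, for every $B$, the members of $\cT(B)$ cover $M^{|x|}$ and are not crossed by $\Phi(x;B)$. It has \emph{exponent} $t$ if $|\cT(B)|=O(|B|^t)$.
\end{defn}

A semialgebraic set has \emph{complexity} at most $c$ if it is a boolean combination of at most $c$ polynomial inequalities of degree at most $c$. A \emph{semialgebraic cell} is a cell in the sense of $o$-minimality. By cylindrical decomposition, a set of bounded complexity is a disjoint union of boundedly many cells of bounded complexity.

From now on, $K$ is $\R$ or a non-archimedean local field with its normalized absolute value. In both cases, for $0<\delta\le1$ the disc $\{t\in K:|t|\le1\}$ has a $\delta$-dense subset of size $O(1/\delta)$.

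Fix $d,D\ge1$. Let $V$ be the space of polynomials of degree at most $D$ on $K^d$, and put
\[
N=\dim V,\qquad \kappa=N^2.
\]
Constants may depend on $K$, $d$ and $D$, but never on the polynomials under consideration. We write $f(\xi)$ for the pairing of $f\in V$ with $\xi\in V^*$, and identify each point of $K^d$ with its evaluation functional.

A \emph{family} is a finite indexed family in $V$, with repetitions allowed. For a family $F$ and $\xi\in V^*$, let $F_0(\xi)$ consist of the members vanishing at $\xi$, and let $F_\times(\xi)$ consist of the others. Given also $\zeta\in V^*$, put
\[
\rho_f(\xi,\zeta)=f(\zeta)/f(\xi)\qquad(f\in F_\times(\xi)).
\]

\begin{defn}
Let $F$ be a family.
\begin{itemize}
\item Two elements $\xi,\zeta\in V^*$ are \emph{$(k,L)$-adjacent over $F$} if $F_0(\xi)=F_0(\zeta)$ and $F_\times(\xi)$ can be split into at most $k$ classes so that $|\rho_f(\xi,\zeta)|\le L|\rho_g(\xi,\zeta)|$ whenever $f,g$ are in the same class.
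\item A set $Z\subseteq V^*$ is \emph{$(k,\eta)$-rigid over $F$} if $F_0(\xi)$ is the same for all $\xi\in Z$, and the remaining members of $F$ can be split into at most $k$ classes so that
\[
\left|\frac{\rho_f(\xi,\zeta)}{\rho_g(\xi,\zeta)}-1\right|\le\eta
\]
for all $\xi,\zeta\in Z$ and all $f,g$ in the same class.
\item A set $S\subseteq K^d$ is \emph{separated over $F$} if no two distinct points of $S$ are $(\kappa,2)$-adjacent over $F$.
\end{itemize}
\end{defn}

Adjacency is symmetric and passes to subfamilies. If $\xi,\zeta$ are $(k,L)$-adjacent and $\zeta,\chi$ are $(k',L')$-adjacent, then $\xi,\chi$ are $(kk',LL')$-adjacent, as we see by intersecting classes. Any two points of a $(k,1)$-rigid set are $(k,2)$-adjacent.

A \emph{maximal basis} of a finite family of vectors is a subfamily that is a basis of its span and has determinant of largest absolute value among such subfamilies. By Cramer's rule, every member of the family has coordinates of absolute value at most $1$ in a maximal basis.

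\section{Covering by Rigid Sets}
In this section we cover $K^d$ by $O(n^d)$ sets that are rigid over a given family of size $n$.

\subsection{The points adjacent to a given point}
The subfamily $F'$ in the next lemma will only be needed for cuttings.

\begin{lem}\label{local}
Let $k\ge1$ and $0<\eta\le1$. There is a constant $A=A(k,\eta)$ such that for every family $F$, every $\xi\in V^*$ and every $L\ge2$ there are a subfamily $F'\subseteq F$ and a collection $\cC$ of subsets of $V^*$, with $|F'|,|\cC|\le L^A$, satisfying the following.
\begin{enumerate}
\item $F'$ contains a basis of $\spn F_0(\xi)$. Every $\zeta$ that is $(k,L)$-adjacent to $\xi$ over $F'$ lies in a member of $\cC$.
\item Every $C\in\cC$ is $(k,\eta)$-rigid over $F$, and its points are $(k,3NL)$-adjacent to $\xi$ over $F$.
\item If $K=\R$, every $C\in\cC$ is defined by at most $A$ homogeneous linear inequalities, strict or weak, and every member of $F$ has constant sign on $C$.
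\end{enumerate}
\end{lem}
\begin{proof}
Put $\delta=\eta/(20NL)$, and let $\Omega$ be a $\delta$-dense subset of the unit disc of size $O(1/\delta)$. Write $\rho_f(\zeta)=\rho_f(\xi,\zeta)$. A \emph{record} is a tuple $w=(w_1,\dots,w_k)$ with $w_s\in\Omega^N$.

For each record we define families $G_1\supseteq\dots\supseteq G_{k+1}$, starting from $G_1=F_\times(\xi)$. Given $G_s$, choose $E_s=(e_{s,j})_j$ in $G_s$ so that the vectors $e_{s,j}/e_{s,j}(\xi)$ form a maximal basis of $(f/f(\xi))_{f\in G_s}$. We make this choice depend only on $G_s$. For $f\in G_s$ write
\[
\frac{f}{f(\xi)}=\sum_j a_{f,j}\frac{e_{s,j}}{e_{s,j}(\xi)},\qquad |a_{f,j}|\le1,
\]
and put $c_{s,f}=\sum_ja_{f,j}w_{s,j}$. Let
\[
H_s=\{f\in G_s:|c_{s,f}|\ge 1/(2L)\},\qquad G_{s+1}=G_s\setminus H_s.
\]
Note that $G_s$ and $E_s$ depend only on $w_1,\dots,w_{s-1}$. Call $w$ \emph{complete} if $G_{k+1}$ is empty.

For a complete record $w$, let $C_w$ be the set of $\zeta\in V^*$ that annihilate $F_0(\xi)$ and for which there are $\lambda_1,\dots,\lambda_k\in K^\times$, positive if $K=\R$, with
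\begin{equation}\label{round}
|\rho_{e_{s,j}}(\zeta)-\lambda_sw_{s,j}|\le\delta|\lambda_s|
\end{equation}
for all $s,j$. Let $\cC$ consist of these sets. Let $F'$ consist of a basis of $\spn F_0(\xi)$ taken from $F_0(\xi)$, the families $E_s$ of all records, and one member of $G_{k+1}$ for each incomplete record. There are $O(NL/\eta)^{kN}$ records, which gives the size bounds.

If \eqref{round} holds for a given $s$ and all $j$, then linearity gives
\begin{equation}\label{approx}
|\rho_f(\zeta)-\lambda_sc_{s,f}|\le N\delta|\lambda_s|=\frac{\eta|\lambda_s|}{20L}\qquad(f\in G_s).
\end{equation}

To prove (1), let $\zeta$ be $(k,L)$-adjacent to $\xi$ over $F'$. Then $\zeta$ annihilates $F_0(\xi)$. We choose $w_s$ and $\lambda_s$ recursively, arbitrarily if $G_s$ is empty. Otherwise $G_s\cap F'$ contains the nonempty family $E_s$. Let $g$ maximize $|\rho_g(\zeta)|$ over $G_s\cap F'$. Take $\lambda_s$ with $|\lambda_s|=|\rho_g(\zeta)|$, positive if $K=\R$, and then take $w_s$ satisfying \eqref{round}.

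Every $f\in G_s\cap F'$ in the adjacency class of $g$ has $|\rho_f(\zeta)|\ge|\lambda_s|/L$, so it belongs to $H_s$ by \eqref{approx}. Thus each step exhausts one of the at most $k$ classes, and $G_{k+1}\cap F'$ is empty. By the definition of $F'$, the record is complete, and $\zeta\in C_w$.

To prove (2), let $\zeta\in C_w$. The families $H_s$ partition $F_\times(\xi)$, and \eqref{approx} gives
\begin{equation}\label{relative}
\rho_f(\zeta)=\lambda_sc_{s,f}(1+\epsilon_f),\qquad |\epsilon_f|\le\eta/10\qquad(f\in H_s).
\end{equation}
In particular $F_0(\zeta)=F_0(\xi)$. Since $1/(2L)\le|c_{s,f}|\le N$, the points $\xi,\zeta$ are $(k,3NL)$-adjacent. For $\zeta,\zeta'\in C_w$ and $f,g\in H_s$, the quotient $\rho_f(\zeta,\zeta')/\rho_g(\zeta,\zeta')$ is a product of two factors $1+\epsilon$ divided by two more, each with $|\epsilon|\le\eta/10$. It is therefore within $\eta$ of $1$.

For (3), the conditions defining $C_w$ are a bounded number of homogeneous linear inequalities in $(\zeta,\lambda_1,\dots,\lambda_k)$, and Fourier--Motzkin elimination removes the $\lambda_s$. The signs are constant by \eqref{relative}.
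\end{proof}

A $(\kappa,1)$-rigid set contains at most one point of a separated set. Hence, with $A=A(\kappa,1)$ and $S$ separated,
\begin{equation}\label{growth}
\text{every point is $(\kappa,L)$-adjacent to at most $L^A$ points of $S$}\qquad(L\ge2).
\end{equation}

\subsection{Bases of squares}
Fix a family $F$. For a subfamily $G$, let $U_G\subseteq V\otimes V$ be the span of the tensors $f\otimes f$ with $f\in G$. Call $I\subseteq G$ a \emph{square basis} of $G$ if $(g\otimes g)_{g\in I}$ is a basis of $U_G$. Then $|I|\le\kappa$. Let $\det I$ be the determinant of this basis with respect to a fixed basis of $U_G$, and define
\[
Q_{G,I}=\det I\cdot\prod_{f\in G\setminus I}f^2.
\]
This polynomial has degree at most $2D|F|$. For $\xi\in K^d$, take $G=F_\times(\xi)$, choose a square basis $I(\xi)$ maximizing $|Q_{G,I}(\xi)|$, and put $Q_\xi=Q_{G,I(\xi)}$. If $F_0(\xi)=F_0(\zeta)$, then $0<|Q_\xi(\zeta)|\le|Q_\zeta(\zeta)|$.

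\begin{lem}\label{squares}
Suppose that $\xi,\zeta\in K^d$ satisfy $F_0(\xi)=F_0(\zeta)$ and $|Q_\zeta(\zeta)|\le T|Q_\xi(\zeta)|$. Then $\xi,\zeta$ are $(\kappa,\kappa^2T)$-adjacent.
\end{lem}
\begin{proof}
Let $G=F_\times(\xi)$, $I=I(\xi)$ and $\rho_f=\rho_f(\xi,\zeta)$. For $f\in G\setminus I$ write
\[
f\otimes f=\sum_{g\in I}b_g\,g\otimes g.
\]
If $b_g\ne0$, replacing $g$ by $f$ gives a square basis $J$ with $Q_{G,J}/Q_{G,I}=\pm b_gg^2/f^2$. Comparing $J$ with $I$ at both points, we get
\[
|b_gg(\xi)^2|\le|f(\xi)|^2,\qquad |b_gg(\zeta)^2|\le T|f(\zeta)|^2\qquad(g\in I).
\]
Now evaluate the tensor identity at the pair $(\xi,\zeta)$. It reads $f(\xi)f(\zeta)=\sum_gb_gg(\xi)g(\zeta)$, so some $g\in I$ satisfies
\[
|f(\xi)f(\zeta)|\le\kappa|b_gg(\xi)g(\zeta)|.
\]
Combined with the bound at $\xi$, this gives $|\rho_f|\le\kappa|\rho_g|$. Combined with the bound at $\zeta$, it gives $|\rho_g|\le\kappa T|\rho_f|$. Placing $f$ in a class with $g$ produces the required partition into $|I|$ classes.
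\end{proof}

\subsection{The rank argument}
\begin{thm}\label{packing}
Every set $S\subseteq K^d$ that is separated over $F$ has size $O((|F|+1)^d)$.
\end{thm}
\begin{proof}
We may assume $S$ is finite. For $\xi,\zeta\in S$ put
\[
u(\zeta,\xi)=Q_\xi(\zeta)/Q_\zeta(\zeta)
\]
if $F_0(\xi)=F_0(\zeta)$, and $u(\zeta,\xi)=0$ otherwise. By Lemma \ref{squares} and \eqref{growth}, for every $\zeta\in S$ and $j\ge1$,
\[
\#\{\xi\in S:|u(\zeta,\xi)|\ge2^{-j}\}\le(\kappa^22^j)^A.
\]
Join distinct $\xi,\zeta\in S$ if $|u(\zeta,\xi)|\ge1/2$ or $|u(\xi,\zeta)|\ge1/2$. This graph has $O(|S|)$ edges, so it has an independent set $S'$ with $|S|=O(|S'|)$. For a sufficiently large constant integer $m$ and every $\zeta\in S'$,
\begin{equation}\label{dominant}
\sum_{\xi\in S'\setminus\{\zeta\}}|u(\zeta,\xi)|^m\le\sum_{j\ge1}(\kappa^22^{j+1})^A2^{-jm}<1.
\end{equation}

We claim that the polynomials
\[
R_\xi=Q_\xi^m\prod_{f\in F_\times(\xi)}f\qquad(\xi\in S')
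\]
are linearly independent. Suppose $\sum c_\xi R_\xi=0$ is a nontrivial relation. Among the families $F_0(\xi)$ with $c_\xi\ne0$, choose one that is maximal under inclusion. Among the points of $S'$ having that family, choose $\zeta$ with $|c_\zeta|$ largest.

If $R_\xi(\zeta)\ne0$, then $F_0(\zeta)\subseteq F_0(\xi)$, and equality holds if also $c_\xi\ne0$. Evaluating the relation at $\zeta$ and dividing by $R_\zeta(\zeta)$ therefore gives
\[
c_\zeta=-\sum_{\xi\ne\zeta,\ F_0(\xi)=F_0(\zeta)}c_\xi\,u(\zeta,\xi)^m.
\]
This contradicts \eqref{dominant}, proving the claim.

Each $R_\xi$ has degree at most $(2m+1)D|F|$. The space of such polynomials in $d$ variables has dimension $O((|F|+1)^d)$.
\end{proof}

\begin{cor}\label{cover}
For $0<\eta\le1$, the space $K^d$ is covered by $O_\eta((|F|+1)^d)$ sets that are $(\kappa,\eta)$-rigid over $F$.
\end{cor}
\begin{proof}
Take a maximal separated set $S$. Every point of $K^d$ is $(\kappa,2)$-adjacent to a point of $S$. Apply Lemma \ref{local} at each point of $S$.
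\end{proof}

We will also need a version of \eqref{growth} with more than $\kappa$ classes.

\begin{lem}\label{degree}
If $S$ is separated over $F$, then every point is $(k,L)$-adjacent over $F$ to $O_{k,L}(1)$ points of $S$.
\end{lem}
\begin{proof}
By Lemma \ref{local}, it suffices to bound $|S\cap Z|$ for a $(k,1)$-rigid set $Z$. The \emph{profile} of a square basis lists how many members it has in each class of $Z$. There are at most $(\kappa+1)^k$ profiles.

Suppose $\xi,\zeta\in S\cap Z$ and $I(\xi),I(\zeta)$ have the same profile. The function
\[
|Q_\zeta/Q_\xi|=\text{constant}\cdot\prod_{f\in I(\xi)}|f|^2\Big/\prod_{f\in I(\zeta)}|f|^2
\]
is at most $1$ at $\xi$. Pairing members of the same class shows that it is at most $4^\kappa$ at $\zeta$. By Lemma \ref{squares}, the two points are $(\kappa,\kappa^24^\kappa)$-adjacent. So \eqref{growth} bounds the number of points with each profile.
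\end{proof}

\section{$\Q_p$ and Other Local Fields}
In this section $K$ is non-archimedean, with valuation ring $\cO$ and uniformizer $\varpi$. Let $\ell\ge2$ be an integer that is nonzero in $K$. The group $\Gamma=(K^\times)^\ell$ is open and has finite index. Fix $h\ge1$ such that the ideal $\fa=\varpi^h\cO$ satisfies $1+\fa\subseteq\Gamma$.

\begin{thm}\label{localfield}
Let $P_1,\dots,P_s\in K[x,y]$, and let $\Phi(x;y)$ be a finite set of boolean combinations of conditions $P_i(x,y)=0$ and $P_i(x,y)\in\gamma\Gamma$ with $\gamma\in K^\times$. Then $\Phi$ has a distal cell decomposition of exponent $|x|$ whose cells are pairwise disjoint. It is defined in the valued field $K$ with constants for $\varpi$, the coefficients of the $P_i$, and representatives of $K^\times/\Gamma$ and $\cO/\fa$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{padic}]
By Macintyre's quantifier elimination \cite{mac}, every finite set of formulas over $\Q_p$ has this form for a suitable $\ell$, with $P_i\in\Z[x,y]$. The ring $\Z_p$ is definable without parameters, and all the constants can be taken in $\Z$. So Theorem \ref{localfield} applies without enlarging the language.
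\end{proof}

We now prove Theorem \ref{localfield}. Let $d=|x|$, and let $D\ge1$ bound the degrees of the $P_i$. Given $B$, let $F$ consist of the polynomials $P_i(x,b)$ with $b\in B$, together with the monomials of degree at most $D$. Then $F$ spans $V$ and $|F|=O(|B|)$.

\subsection{The cells}
For $\xi\in K^d$ put $W=\spn F_0(\xi)$. For each $I\subseteq F_\times(\xi)$ that maps to a basis of $V/W$, define
\[
\mu_I(\xi)=\det I\Big/\prod_{f\in I}f(\xi).
\]
Here the determinant is taken in a fixed basis of $V/W$ that depends only on $W$. Call a vector \emph{primitive} if its entries lie in $\cO$ and at least one is a unit.

\begin{defn}\label{equiv}
For $\xi,\zeta\in K^d$, write $\xi\sim\zeta$ if
\begin{enumerate}
\item[(i)] $F_0(\xi)=F_0(\zeta)$;
\item[(ii)] $\rho_f(\xi,\zeta)\in\Gamma$ for all $f\in F_\times(\xi)$;
\item[(iii)] the vectors $(\mu_I(\xi))_I$ and $(\mu_I(\zeta))_I$ have primitive scalar multiples that are congruent modulo $\fa$.
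\end{enumerate}
\end{defn}

This is an equivalence relation. By (i) and (ii), its classes are not crossed by $\Phi(x;B)$. They will be our cells.

\subsection{Counting the cells}
\begin{lem}\label{count}
The relation $\sim$ has $O(|B|^d)$ classes.
\end{lem}
\begin{proof}
By Corollary \ref{cover} with $\eta=|\varpi|^h$, it suffices to show that a $(\kappa,\eta)$-rigid set $Z\subseteq K^d$ meets $O(1)$ classes of $\sim$. Condition (i) holds throughout $Z$. Since $1+\fa\subseteq\Gamma$, condition (ii) need only be checked for one polynomial from each of the at most $\kappa$ classes into which $Z$ splits $F$.

For (iii), fix $\xi_0\in Z$, and define the profile of a basis $I$ as in Lemma \ref{degree}. If $I,J$ have the same profile, then
\[
\frac{\mu_I(\xi)}{\mu_J(\xi)}\in\frac{\mu_I(\xi_0)}{\mu_J(\xi_0)}(1+\fa)\qquad(\xi\in Z).
\]
For each profile choose a basis $J$ maximizing $|\mu_J(\xi_0)|$. For every $I$ with that profile, $\mu_I/\mu_J$ takes values in $\cO$ and is constant modulo $\fa$ on $Z$. Thus (iii) need only be checked on the coordinates indexed by the $O(1)$ chosen bases. As $K^\times/\Gamma$ and $\cO/\fa$ are finite, the lemma follows.
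\end{proof}

\subsection{Defining the cells}
A \emph{presentation} consists of the following data.
\begin{itemize}
\item A basis $e_1,\dots,e_N$ of $V$ taken from $F$, and an integer $1\le\nu\le N$. We write $f=\sum_ia_i(f)e_i$ for $f\in V$.
\item A coset $\gamma_i\Gamma$ for each $i\le\nu$.
\item For all distinct $i,j\le\nu$, a member $g_{ij}\in F$ with $a_i(g_{ij})\ne0$, and a residue class $\tau_{ij}\in\cO/\fa$.
\end{itemize}
It presents the set $\Delta$ of all $\xi\in K^d$ such that
\begin{equation}\label{cell}
e_i(\xi)=0\ \ (i>\nu),\qquad e_i(\xi)\in\gamma_i\Gamma\ \ (i\le\nu),\qquad
\frac{a_j(g_{ij})e_j(\xi)}{a_i(g_{ij})e_i(\xi)}\in\tau_{ij}.
\end{equation}
For $i\le\nu$ put $u_{f,i}=a_i(f)e_i/f$. Call a polynomial $f\in V$ \emph{steady} if one of the following holds:
\begin{itemize}
\item $f\in\spn(e_{\nu+1},\dots,e_N)$;
\item $f$ has no zero on $\Delta$, and each $u_{f,i}$ maps $\Delta$ into a single residue class in $\cO/\fa$.
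\end{itemize}
The presentation is \emph{admissible} if $\Delta$ is nonempty, every member of $F$ is steady, and each $u_{g_{ij},i}$ takes unit values on $\Delta$.

\begin{lem}\label{isclass}
Every admissible presentation presents a class of $\sim$.
\end{lem}
\begin{proof}
Fix $\xi\in\Delta$. By steadiness, $F_0$ is constant on $\Delta$ and spans $W=\spn(e_{\nu+1},\dots,e_N)$. Thus $I=(e_1,\dots,e_\nu)$ is a basis of $V/W$. At every point $\zeta$ with $F_0(\zeta)=F_0(\xi)$, every basis $J\subseteq F_\times(\xi)$ of $V/W$ satisfies
\begin{equation}\label{minor}
\mu_J(\zeta)/\mu_I(\zeta)=\pm\det\bigl(u_{f,i}(\zeta)\bigr)_{f\in J,\ i\le\nu}.
\end{equation}
Each $u_{f,i}$ that is not identically zero occurs, up to sign, among these determinants: take $J$ to be $I$ with $e_i$ replaced by $f$.

At $\xi$ all the $u_{f,i}$ lie in $\cO$, so the vector $(\mu_J(\xi)/\mu_I(\xi))_J$ is primitive, with $I$-coordinate $1$. Consequently, given (i), condition (iii) for $\xi,\zeta$ is equivalent to
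\begin{equation}\label{cong}
u_{f,i}(\zeta)\in u_{f,i}(\xi)+\fa\qquad(f\in F_\times(\xi),\ i\le\nu).
\end{equation}

If $\zeta\in\Delta$, then \eqref{cong} holds by steadiness. For $f\in F_\times(\xi)$ we have $\sum_iu_{f,i}(\xi)=1$, so some $u_{f,i}(\xi)$ is a unit. Then \eqref{cong} gives
\[
\rho_f(\xi,\zeta)\in\rho_{e_i}(\xi,\zeta)(1+\fa)\subseteq\Gamma.
\]
Hence $\zeta\sim\xi$.

Conversely, let $\zeta\sim\xi$. The first two conditions in \eqref{cell} hold at $\zeta$ by (i) and (ii). The quotient in the third condition is $u_{g_{ij},j}/u_{g_{ij},i}$, and its denominator is a unit at $\xi$. So that condition holds at $\zeta$ by \eqref{cong}.
\end{proof}

\begin{lem}\label{exists}
Every $\xi\in K^d$ lies in a set with an admissible presentation.
\end{lem}
\begin{proof}
Choose a basis $e_{\nu+1},\dots,e_N$ of $W=\spn F_0(\xi)$ from $F_0(\xi)$. Complete it by the basis $I=(e_1,\dots,e_\nu)$ of $V/W$ that maximizes $|\mu_I(\xi)|$. By \eqref{minor}, $u_{f,i}(\xi)\in\cO$ for all $f\in F_\times(\xi)$.

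Say that $i$ \emph{leads} $f$ if $u_{f,i}(\xi)$ is a unit. Every $f\in F_\times(\xi)$ is led by some index, and $i$ leads $e_i$. Among the $f$ led by $i$, let $g_{ij}$ maximize $|a_j(f)/a_i(f)|$. Choose $\gamma_i$ and $\tau_{ij}$ so that $\xi$ satisfies \eqref{cell}. This is possible because $u_{g_{ij},j}(\xi)/u_{g_{ij},i}(\xi)\in\cO$.

The members of $F_0(\xi)$ are steady. Let $f\in F_\times(\xi)$ be led by $i$, and put
\[
t_j=\frac{a_j(f)e_j}{a_i(f)e_i}\qquad(j\le\nu).
\]
Then $t_i=1$. For $j\ne i$, the choice of $g_{ij}$ makes $t_j$ an $\cO$-multiple of the corresponding quotient in \eqref{cell}. So each $t_j$ takes values in $\cO$ and is constant modulo $\fa$ on $\Delta$.

The sum $\sum_jt_j$ equals the unit $1/u_{f,i}(\xi)$ at $\xi$, so it is a unit throughout $\Delta$. On $\Delta$ we have $f=a_i(f)e_i\sum_jt_j$ and $u_{f,j}=t_j/\sum_{j'}t_{j'}$. Thus $f$ is steady, and $u_{f,i}$ takes unit values on $\Delta$. Taking $f=g_{ij}$ gives the last admissibility condition.
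\end{proof}

\begin{proof}[Proof of Theorem \ref{localfield}]
A presentation is specified by a tuple $\bar b$ of $N+N^2$ elements of $B$, some possibly unused, and by discrete data from a fixed finite set. These data are $\nu$, the cosets, the residue classes, and the choice of a monomial or some $P_i$ in each position. By Cramer's rule, each choice of discrete data turns \eqref{cell} into a formula $\psi(x;\bar y)$. Let $\Psi$ consist of these formulas.

Let $\theta_\psi(y;\bar y)$ say that at least one of the following happens:
\begin{itemize}
\item the data given by $\psi$ and $\bar y$ do not form a presentation;
\item $\Delta$ is empty, or some $u_{g_{ij},i}$ fails to take unit values on $\Delta$;
\item a monomial of degree at most $D$, or one of the polynomials $P_i(x,y)$, is not steady.
\end{itemize}
These conditions are first order. The presentation given by $\psi$ and $\bar b$ is admissible exactly when no $b\in B$ satisfies $\theta_\psi(b;\bar b)$. By Lemmas \ref{isclass} and \ref{exists}, $\cT(B)$ is the set of classes of $\sim$. Lemma \ref{count} bounds its size.
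\end{proof}

\section{Real Closed Fields}
In this section we prove Theorem \ref{real}. Once the constants, the formulas $\Psi$, and the numbers $n$, $r$ and $|B|$ are fixed, each assertion is first order. So we may work over $K=\R$.

\subsection{The partition}\label{partition}
Let $S$ be a maximal separated set over $F$. For $\xi\in S$, let $\cC(\xi)$ be the collection given by Lemma \ref{local} with $k=\kappa$, $L=2$ and $\eta=1$. By Theorem \ref{packing}, these collections have $O((|F|+1)^d)$ members in total. Together they cover $\R^d$, and every member of $F$ has constant sign on each of them. Their traces on $\R^d$ have bounded complexity, since a linear inequality on $V^*$ restricts to a polynomial inequality of degree at most $D$.

The points of a member of $\cC(\xi)$ are $(\kappa,6N)$-adjacent to $\xi$. So if a member of $\cC(\xi)$ meets a member of $\cC(\xi')$, then $\xi,\xi'$ are $(\kappa^2,36N^2)$-adjacent. By Lemma \ref{degree}, each of our sets therefore meets only $O(1)$ others.

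List the traces as $\Delta_1,\Delta_2,\dots$, and replace $\Delta_i$ by $\Delta_i\setminus\bigcup_{j<i}\Delta_j$. Only $O(1)$ of the removed sets meet $\Delta_i$, so the complexity stays bounded. Splitting each resulting set into $O(1)$ cells proves part (1).

\subsection{Cells defined over the parameter set}
By quantifier elimination, the truth values of the formulas in $\Phi$ are determined by the signs of finitely many $P_i\in\Z[x,y]$. Let $F$ consist of the $P_i(x,b)$ with $b\in B$ and the monomials of degree at most $D$. Consider a nonempty member $C$ of one of the collections $\cC(\xi)$ above.

Let $\Pi\subseteq V^*$ be the closed cone defined by requiring $f\ge0$, $f\le0$ or $f=0$ for each $f\in F$, according to the sign of $f$ on $C$. It is pointed, because $F$ spans $V$. By Lemma \ref{local}(3), the closure of $C$ is a subcone of $\Pi$ with $O(1)$ generators. By Carath\'eodory's theorem, each generator is a nonnegative combination of at most $N$ extreme rays of $\Pi$. Hence $C$ lies in the cone generated by a set $\mathcal R$ of $O(1)$ extreme rays of $\Pi$.

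For each nonempty $\mathcal R'\subseteq\mathcal R$, consider the points of $\R^d$ that are combinations of the rays in $\mathcal R'$ with strictly positive coefficients. These $O(1)$ sets cover $C\cap\R^d$. No $f\in F$ takes opposite signs on $\Pi$, so every $f$ has constant sign on each of these sets.

An extreme ray of $\Pi$ lies in the common kernel of $N-1$ independent members of $F$. A generator of the ray is singled out by requiring a specified monomial to take a specified value $\pm1$. Thus each of our sets is defined by one of finitely many fixed formulas, with boundedly many parameters from $B$. This proves part (3).

\subsection{Cuttings}
Fix $F$ of size $n$ and $1\le r\le n$. For each subfamily $R\subseteq F$, fix a maximal set $S(R)$ that is separated over $R$. Define
\[
X_{k,L}(\xi,R)=\left\{f\in F:\ \begin{array}{l}f\notin\spn R_0(\xi),\text{ and }f(\zeta)=0\text{ for some }\zeta\in V^*\\ \text{that is $(k,L)$-adjacent to $\xi$ over $R$}\end{array}\right\},
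\]
and put $\omega(\xi,R)=\frac rn|X_{\kappa,6N}(\xi,R)|$.

Apply Section \ref{partition} to $R$. Each $\xi\in S(R)$ accounts for $O(1)$ cells, and each of them lies in some $C\in\cC(\xi)$. The set $C$ is convex and annihilates $R_0(\xi)$. So every $f\in F$ with nonconstant sign on such a cell belongs to $X_{\kappa,6N}(\xi,R)$.

\begin{lem}\label{decay}
Let $R$ contain each member of $F$ independently with probability $r/n$. For $t\ge0$, the expected number of $\xi\in S(R)$ with $\omega(\xi,R)\ge t$ is $O(e^{-t/2}r^d)$.
\end{lem}
\begin{proof}
Form $R'$ by keeping each member of $R$ independently with probability $1/2$. For $\xi\in S(R)$, apply Lemma \ref{local} to $R$ and $\xi$ with $k=\kappa^3$, $L=24N$ and $\eta=1$. Call $\xi$ \emph{retained} if $R'$ contains the resulting subfamily of size $O(1)$. Given $R$, this has probability bounded below by a positive constant. It therefore suffices to count the retained points with $\omega(\xi,R)\ge t$.

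If $\xi$ is retained, then $\spn R'_0(\xi)=\spn R_0(\xi)$, and
\begin{equation}\label{lift}
\begin{gathered}
\text{every $\zeta$ that is $(\kappa^3,24N)$-adjacent to $\xi$ over $R'$}\\
\text{is $(\kappa^3,72N^2)$-adjacent to $\xi$ over $R$.}
\end{gathered}
\end{equation}
Assign to $\xi$ a point $\xi'\in S(R')$ that is $(\kappa,2)$-adjacent to it over $R'$. By \eqref{lift} and Lemma \ref{degree}, each $\xi'$ is assigned to $O(1)$ retained points.

Put $X(\xi')=X_{\kappa^2,12N}(\xi',R')$. This family depends only on $R'$ and $\xi'$. Composing adjacencies over $R'$ shows that it contains $X_{\kappa,6N}(\xi,R)$. It is also disjoint from $R$. Indeed, suppose $f\in R$ vanishes at some $\zeta$ that is $(\kappa^2,12N)$-adjacent to $\xi'$ over $R'$. Then \eqref{lift} applies to $\zeta$, so $f\in R_0(\xi)\subseteq\spn R'_0(\xi')$, and $f\notin X(\xi')$.

It remains to count the $\xi'\in S(R')$ such that $X(\xi')$ has at least $tn/r$ members and is disjoint from $R$. Given $R'$, the members of $F\setminus R'$ belong to $R$ independently, each with probability at least $r/(2n)$. So each $\xi'$ is counted with conditional probability at most $e^{-t/2}$. Finally, by Theorem \ref{packing},
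\[
\mathbb E|S(R')|=O\bigl(\mathbb E(|R'|+1)^d\bigr)=O(r^d).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}(2)]
By Lemma \ref{decay}, some $R$ satisfies
\begin{equation}\label{moment}
\sum_{\xi\in S(R)}(2+\omega(\xi,R))^{d+1}=O(r^d).
\end{equation}
Fix $\xi\in S(R)$, and write $X=X_{\kappa,6N}(\xi,R)$ and $t=2+\omega(\xi,R)$.

Consider the ranges $\{f\in X:f\text{ has nonconstant sign on }\Delta\}$, where $\Delta$ has the complexity allowed in part (1). They come from a fixed semialgebraic family, so they have bounded VC dimension. By the $\varepsilon$-net theorem \cite{hw}, some subfamily of $X$ of size $O(t\log t)$ meets every range with more than $|X|/t$ members.

Apply part (1) to this subfamily. We obtain $O(t^{d+1})$ cells, on each of which at most $|X|/t\le n/r$ members of $X$ have nonconstant sign. Intersect them with the $O(1)$ cells that $\xi$ accounts for, and split each intersection into $O(1)$ cells. Doing this for all $\xi\in S(R)$ gives the required partition, whose size is $O(r^d)$ by \eqref{moment}.
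\end{proof}

The choice of a maximal separated set in Section \ref{partition} is not given by a formula. The following part of a question in \cite[Section 4]{anderson} therefore remains open.

\begin{problem}
Over a real closed field, can $O(|B|^{|x|})$ cells be selected by formulas $\theta_\psi$ as in Definition \ref{dcd}? Does Theorem \ref{real}(3) hold in every $o$-minimal structure?
\end{problem}

\section{Zarankiewicz's Problem}\label{zar}
\subsection{Background}
For $E\subseteq M^{|x|}\times M^{|y|}$, write $E(P,Q)=E\cap(P\times Q)$. This graph is $K_{k,k}$\emph{-free} if it contains no product of two $k$-element sets. We use the following consequence of the distal cutting lemma.

\begin{fact}[{\cite[Theorem 5.7]{cgs}}]\label{cgsfact}
Let $a,b\ge2$ be integers, and let $E$ be defined by an instance of a formula $\varphi(x,y;z)$. Suppose that $\varphi(x;y,z)$ has a distal cell decomposition of exponent $a$, and that $\varphi(y;x,z)$ has $O(n^b)$ types in the variable $y$ over $n$ parameters. Then for every $k$ there is a constant $\alpha=\alpha(\varphi,k)$ such that, whenever $|P|=m$, $|Q|=n$ and $E(P,Q)$ is $K_{k,k}$-free,
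\begin{equation}\label{zbound}
|E(P,Q)|\le\alpha\left(m^{\frac{(a-1)b}{ab-1}}n^{\frac{a(b-1)}{ab-1}}+m+n\right).
\end{equation}
\end{fact}

For a definable $E\subseteq\Q_p^a\times\Q_p^b$, Anderson \cite{anderson} obtained \eqref{zbound} with $3a-2$ and $2b-1$ in place of $a$ and $b$.

In positive characteristic, Bays and Martin \cite{bm} proved power savings in fields that have a valuation with finite residue field $\F_q$. For points and lines over such fields, Tartarotti \cite{tartarotti} obtained $O_q(m^{8/9}n^{5/9}+m+n)$ incidences. Lewko \cite{lewko} proved the bound $O(m^{2/3}n^{2/3}+m+n+mn/p)$ over every field of characteristic $p$. When $p$ is fixed, its last term has the order of the trivial bound.

\subsection{New Results in Local Fields}
The next corollary has the same exponents as the real semialgebraic bound of \cite{fpssz}.

\begin{cor}\label{zarcor}
Let $a,b\ge2$ and $E\subseteq K^a\times K^b$. Suppose that $K=\Q_p$ and $E$ is definable, or that $K$ is any non-archimedean local field and $E$ is a boolean combination of polynomial equations. Then \eqref{zbound} holds whenever $E(P,Q)$ is $K_{k,k}$-free, with $\alpha$ depending only on $K$, $E$ and $k$.
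\end{cor}
\begin{proof}
Theorem \ref{padic} or Theorem \ref{localfield}, applied to both partitions of the variables, gives the two hypotheses of Fact \ref{cgsfact}.
\end{proof}

\begin{cor}\label{st}
Let $K$ be a field of positive characteristic that has a valuation with residue field $\F_q$. Then $m$ points and $n$ lines in $K^2$ have $O_q(m^{2/3}n^{2/3}+m+n)$ incidences.
\end{cor}
\begin{proof}
First let $K=\F_q((t))$. Vertical lines contribute at most $m$ incidences. For the other lines, apply Corollary \ref{zarcor} to the $K_{2,2}$-free relation $x_2=y_1x_1+y_2$.

In general we may assume that the valuation is nontrivial, since otherwise $K=\F_q$. Anscombe and Fehm \cite{af} proved that equicharacteristic, henselian, nontrivially valued fields with the same residue field satisfy the same existential sentences. So any finite incidence pattern realized in $K$, and hence in its henselization, is also realized in $\F_q((t))$.
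\end{proof}

The bound is attained over $\F_q(t)$ by the usual grid construction. Take the pairs $(u,v)\in\F_q[t]^2$ with $\deg u<j$ and $\deg v<2j$, both as points and as the slopes and intercepts of lines. This gives $q^{3j}$ points, $q^{3j}$ lines and $q^{4j}$ incidences.

\end{document}
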